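\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{exa}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T^d}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\title[Ergodicity of forced conservation laws]{Unique ergodicity of stochastically forced scalar conservation laws with polynomial flux in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

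\begin{document}

\begin{abstract}
We study inviscid scalar conservation laws on the torus, driven by an additive noise that is white in time. Our first main result states that, for every nondegenerate polynomial flux and in every dimension, there is exactly one invariant measure with a given mean, and that it attracts all integrable data uniformly. This covers the multidimensional Burgers equation. Earlier results in several dimensions required the flux to grow at most cubically for existence, and at most quadratically for uniqueness.

The proof recovers the increments of a solution from its variation along characteristics, following the theory of intrinsic graphs in Carnot groups. As a by-product we bound all the moments of the solution independently of the initial datum. We also prove uniqueness for general fluxes of polynomial growth.
\end{abstract}

\maketitle
\tableofcontents

\section{Notation}
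\begin{tabular}{c p{0.72\textwidth}}
$L^1_c$ & Functions in $L^1(\T)$ with mean $c$, where $\T=\R^d/\Z^d$.\\
$z=(t,x)$, $\B$ & A point of $\R^{1+d}$, and the closed unit ball of $\R^{1+d}$.\\
$a$, $\gamma$ & The velocity $a=A'$ and the characteristic direction $\gamma=(1,a)$.\\
$u(t;s,b)$ & The solution with datum $b$ at time $s$. We omit $s$ when $s=0$.\\
$f$, $m$ & Kinetic function and kinetic measure. See \eqref{eq:kin}.\\
$y_p,\rho,\bar m,\sigma$ & Averaged quantities attached to a solution. See \eqref{eq:avg}.\\
$\|\cdot\|_I$, $K_I$, $M_I$ & Norm, box and frame of an interval $I$. See Definition \ref{def:box}.\\
$J^r$ & The enlarged time interval $J+[-r,r]$.
\end{tabular}

\section{Introduction}

\subsection{A short history of the problem}
Consider the equation
\begin{equation}\label{eq:main}
du+\dv A(u)\,dt=dW\quad\text{on }\T,\qquad W(t,x)=\sum_k g_k(x)\beta_k(t).
\end{equation}
Here the $\beta_k$ are independent two-sided Brownian motions, and throughout the paper
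\begin{equation}\label{eq:noise}
\int_{\T}g_k=0,\qquad \sum_k\|g_k\|_{C^1}<\infty.
\end{equation}
The noise supplies energy at a constant rate, and only shocks can remove it. The basic question is whether these two effects balance in a unique statistical equilibrium.

For $d=1$ and $A(u)=u^2/2$, a positive answer was given by E, Khanin, Mazel and Sinai \cite{EKMS}. Their approach is variational. It extends to Hamilton--Jacobi equations in several dimensions \cite{IK,DS}, but not to \eqref{eq:main}, which has no potential when $d\ge2$. Other one-dimensional results concern convex fluxes \cite{Bor} or a fixed positive viscosity \cite{MR}.

The closest work to ours is that of Debussche and Vovelle \cite{DV15}, who treat every dimension. They assume a nondegeneracy condition on $a=A'$ that is uniform on the whole real line, and they prove that
\begin{itemize}
\item an invariant measure exists if $|a'(v)|\le C(1+|v|)$;
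\item it is unique if $|a'(v)|\le C$.
\end{itemize}
See \cite{CP} for an extension of their method to degenerate parabolic equations. To our knowledge these growth restrictions have not been removed. They are severe, because the velocity of a nondegenerate polynomial flux has degree at least $d$. Thus no such flux is covered by the uniqueness statement when $d\ge2$, nor by the existence statement when $d\ge3$. This excludes the model case, the multidimensional Burgers equation
\begin{equation}\label{eq:burgers}
du+\Big(u\,\partial_1u+\frac{u^2}{2}\partial_2u+\dots+\frac{u^d}{d!}\partial_du\Big)dt=dW.
\end{equation}

\subsection{Main theorems}

\textbf{Definitions \& statements}. We work with the following class of fluxes.

\begin{defi}[Uniformly nonlinear flux]\label{def:UN}
A flux $A\in C^2(\R;\R^d)$ is \emph{uniformly nonlinear} if $\xi\cdot a$ is nonconstant for every $\xi\in\R^d\setminus\{0\}$, and there is $\kappa\ge1$ such that
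\begin{equation}\label{eq:UN}
|I|\max_I|\xi\cdot a'|\le\kappa\,\osc_I(\xi\cdot a)
\end{equation}
for every compact interval $I$ and every $\xi\in\R^d$.
\end{defi}

By Markov's inequality, \eqref{eq:UN} holds for \textbf{every polynomial flux}, with $\kappa=(\deg a)^2$. So a polynomial flux is uniformly nonlinear exactly when no $\xi\cdot A$ with $\xi\neq0$ is affine.

\begin{theorem}\label{thm:erg}
Let $A$ be uniformly nonlinear and let $c\in\R$. The following facts hold.
\begin{itemize}
\item[(a)] For all $b,b'\in L^1_c$, almost surely $\|u(t;b)-u(t;b')\|_{L^1}\to0$ as $t\to\infty$. Moreover
\[
\omega(t):=\sup_{b,b'\in L^1_c}\E\|u(t;b)-u(t;b')\|_{L^1}\longrightarrow0 .
\]
\item[(b)] There is exactly one invariant probability measure $\mu_c$ on $L^1_c$. For every $b\in L^1_c$, the Wasserstein distance $W_1$ between the law of $u(t;b)$ and $\mu_c$ is at most $\omega(t)$.
\item[(c)] Up to modifications, there is exactly one $L^1_c$-valued solution $(u^*(t))_{t\in\R}$ adapted to the past increments of the noise. Its law at each time is $\mu_c$.
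\end{itemize}
\end{theorem}

Theorem \ref{thm:erg} rests on estimates that do not depend on the initial datum.

\begin{theorem}\label{thm:bounds}
Let $A$ be uniformly nonlinear and let $c\in\R$. There is $n\ge1$, equal to $\deg a$ if $A$ is a polynomial, such that for every $b\in L^1_c$ the solution $u=u(\cdot\,;b)$ satisfies
\begin{align}
\E\|u(t)\|_{L^q}^q&\le C_q(1+t^{-q}), && t>0,\ 1\le q<\infty,\label{eq:mom}\\
\int_t^{t+1}\E\|u(s,\cdot+h)-u(s)\|_{L^1}\,ds&\le C|h|^{\frac1{n+2}}, && t\ge1,\ h\in\R^d.\label{eq:reg}
\end{align}
The constants are independent of $b$. In particular $\int\|b\|_{L^q}^q\,d\mu_c(b)<\infty$ for every $q<\infty$, and $\mu_c$ is concentrated on $W^{s,1}(\T)$ for every $s<1/(n+2)$.
\end{theorem}

For uniqueness alone, much less is needed.

\begin{theorem}\label{thm:uniq}
Let $A\in C^2(\R;\R^d)$, with $A''$ of polynomial growth, and let $c\in\R$. Assume that
\begin{equation}\label{eq:lattice}
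\text{for every }\xi\in\Z^d\setminus\{0\},\ \xi\cdot A\text{ is not affine in any neighborhood of }c.
\end{equation}
Then there is at most one invariant probability measure on $L^1_c$.
\end{theorem}

\textbf{Comments on the statements}. No nondegeneracy of the noise is assumed; it may act on a single Fourier mode. By Theorem \ref{thm:uniq}, under \eqref{eq:noise} the invariant measure of \cite{DV15} is unique in the whole range in which it is constructed there. Remark \ref{rem:sharp} discusses the sharpness of the hypotheses and of \eqref{eq:mom}.

We give no rate for $\omega(t)$, and we do not claim that the exponent in \eqref{eq:reg} is optimal. Existence is proved only under Definition \ref{def:UN}, which does not contain all the non-polynomial fluxes of \cite{DV15}.

\medskip
\textbf{The link with intrinsic graphs}. Antonelli, Di Donato, Don and Le Donne \cite{ADDL} study an intrinsic graph in a Carnot group through its projected vector fields. They estimate the increment of the graphing map between two points by joining the points with integral curves of these fields. They do so in a way that is invariant under intrinsic translations and dilations. In the Engel group the horizontal projected field of a map $u$ is $\partial_t+u\partial_1+\frac{u^2}2\partial_2$, which is the operator in \eqref{eq:burgers} for $d=2$.

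We adapt that scheme. Shocks and noise destroy the integral curves, so we replace a finite chain of curves by a smooth superposition of characteristic directions, and we measure the error with the kinetic equation. Invariance is what removes the growth restrictions. An isotropic averaging lemma weights the dissipation at the level $v$ by $|a'(v)|$, whereas in the intrinsic boxes all the constants are independent of the level.

Several ingredients have precedents. Chains of characteristics at neighboring levels appear in \cite{Mar,ACCM}, and the anisotropic scaling of \eqref{eq:burgers} is exploited in \cite{Sil,SS}. The exponent $1/(n+2)$ is known for deterministic equations with polynomial velocity $v^n$, see \cite{COW,GL}. The use of time intervals on which the noise is small comes from \cite{DS,Bor,DV15}.

\subsection{Structure of the paper}
Section \ref{sec:prel} collects the results that we quote. Section \ref{sec:box} introduces the intrinsic boxes and proves the estimate on increments. Section \ref{sec:main} contains the proofs of the three theorems, and Section \ref{sec:ex} gives examples.

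\section{Preliminaries}\label{sec:prel}

In this section $A\in C^2$ and $A''$ has polynomial growth. We set $G^2:=\sum_kg_k^2$. Functions and measures on $\T$ are identified with their periodic extensions.

\subsection{Kinetic solutions}
We recall two facts from \cite{DV10,DV15}. They extend the kinetic formulation of \cite{LPT}.

\smallskip
\noindent(S1) For $b\in L^\infty(\T)$, equation \eqref{eq:main} has a unique kinetic solution $u$. It is adapted, its paths are continuous in $L^1$, and $\E\sup_{t\le T}\|u(t)\|_{L^p}^p<\infty$ for all finite $p,T$. Set $f(z,v):=\one_{\{u(z)>v\}}$. There is a random measure $m\ge0$, with $\E\,m([0,T]\times\T\times\R)<\infty$ for all $T$, such that for every $\varphi\in C^1_c([0,\infty)\times\T\times\R)$, almost surely,
\begin{equation}\label{eq:kin}
\begin{split}
\iint f\,\gamma(v)\cdot\nabla_z\varphi\,dz\,dv+\iint (f\varphi)|_{t=0}\,dx\,dv
=\int\partial_v\varphi\,dm&-\frac12\int G^2\,\partial_v\varphi(z,u)\,dz\\
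&-\sum_k\iint g_k\,\varphi(t,x,u)\,dx\,d\beta_k .
\end{split}
\end{equation}

\noindent(S2) For $s\le t$, the solution maps $b\mapsto u(t;s,b)$ are almost surely $1$-Lipschitz for the $L^1$ norm. They therefore extend to $L^1(\T)$. They preserve the mean, they depend only on the increments of the noise in $[s,t]$, and $u(t;s',b)=u(t;s,u(s;s',b))$ almost surely for $s'\le s\le t$.

\smallskip
For a solution with bounded datum, a time interval $J$ and a Borel set $V\subset\R$, we define
\begin{equation}\label{eq:avg}
\begin{gathered}
y_p(t):=\E\int_{\T}|u(t)|^p\,dx,\qquad y_0:=1,\qquad
\rho(J\times V):=\E\big|\{z\in J\times\T:u(z)\in V\}\big|,\\
\bar m(J\times V):=\E\,m(J\times\T\times V),\qquad \sigma:=\rho+\bar m .
\end{gathered}
\end{equation}
Testing \eqref{eq:kin} with truncations of $\psi(t)|v|^{p-2}v$ gives the usual energy inequality: for $p\ge2$ and $0\le s<t$,
\begin{equation}\label{eq:energy}
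y_p(t)+p(p-1)\int_{(s,t)\times\R}|v|^{p-2}\,d\bar m\le y_p(s)+\frac{p(p-1)}2\|G\|_\infty^2\int_s^ty_{p-2}.
\end{equation}

\subsection{The unforced equation}
Let $S_t$ be the semigroup of entropy solutions of $\partial_tu+\dv A(u)=0$ on $\T$.

\begin{prop}[{\cite{Daf,Pan}}]\label{prop:decay}
If \eqref{eq:lattice} holds and $b\in L^\infty\cap L^1_c$, then $\|S_tb-c\|_{L^1}\to0$ as $t\to\infty$.
\end{prop}

\begin{prop}[Kuznetsov's estimate, see \cite{BP}]\label{prop:kuz}
Let $w\in C([0,T];L^1(\T))$, with $|w|\le R$ and $w(0)=b\in C^1(\T)$. Assume that for every $k\in[-R,R]$
\[
\partial_t|w-k|+\dv\big(\sgn(w-k)(A(w)-A(k))\big)\le\dv H_k+H'_k
\]
in distributions, where $|H_k|+|H'_k|\le\eta\le1$. Then $\|w(T)-S_Tb\|_{L^1}\le C\sqrt\eta$, with $C$ depending only on $A,R,T$ and $b$.
\end{prop}

\section{Intrinsic boxes and increments of solutions}\label{sec:box}

In this section $A$ is uniformly nonlinear, and constants depend only on $d$, $A$ and $\|G\|_\infty$ unless otherwise stated. In Section \ref{sub:boxes} we show that any displacement in an intrinsic box is a superposition of characteristic directions. In Section \ref{sub:incr} we use this to estimate increments, first for averages of $f$ and then for $f$ itself.

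\subsection{Definition of the boxes and main properties}\label{sub:boxes}

\begin{defi}[Intrinsic boxes]\label{def:box}
For a compact interval $I$ of positive length and $\zeta=(\tau,\xi)\in\R^{1+d}$ we set
\[
\|\zeta\|_I:=\max_{v\in I}|\zeta\cdot\gamma(v)|,\qquad K_I:=\operatorname{conv}\{\pm\gamma(v):v\in I\}.
\]
Thus $\|\cdot\|_I$ is the support function of $K_I$. By Lemma \ref{lem:doubling} below it is a norm, so John's theorem provides an invertible matrix $M_I$ with
\begin{equation}\label{eq:john}
M_I\B\subset K_I\subset\sqrt{d+1}\,M_I\B .
\end{equation}
\end{defi}

\begin{lem}\label{lem:doubling}
The following facts hold.
\begin{itemize}
\item[(a)] There is $n\ge1$ such that $\|\zeta\|_I\le C(|I|/|I'|)^n\|\zeta\|_{I'}$ whenever $I'\subset I$. If $A$ is a polynomial, one can take $n=\deg a$.
\item[(b)] Each $\|\cdot\|_I$ is a norm, and $a'$ has polynomial growth. Condition \eqref{eq:lattice} holds for every $c$.
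\item[(c)] For $\Lambda\ge1$ one has $\|(\tau,\xi)\|_{[-\Lambda,\Lambda]}\ge C^{-1}\Lambda|\xi|$.
\end{itemize}
\end{lem}
\begin{proof}
By \eqref{eq:UN},
\begin{equation}\label{eq:markov}
|I|\max_I|\zeta\cdot\gamma'|\le2\kappa\|\zeta\|_I .
\end{equation}
If $I'\subset I$ and $|I\setminus I'|\le|I|/(4\kappa)$, this gives $\|\zeta\|_I\le\|\zeta\|_{I'}+\frac12\|\zeta\|_I$. Iterating, we get (a). For polynomials, (a) with $n=\deg a$ is the Remez inequality.

If $\|\zeta\|_I=0$, then $\zeta\cdot\gamma\equiv0$ by (a), and so $\zeta=0$. Hence $\|\cdot\|_I$ is a norm, and no $\xi\cdot a$ with $\xi\ne0$ is constant on an interval. The growth of $a'$ follows from (a) and \eqref{eq:markov}. This proves (b).

By (b) and compactness, $\max_{[-1,1]}|\xi\cdot a'|\ge C^{-1}|\xi|$. Now (c) follows from \eqref{eq:markov} with $I=[-\Lambda,\Lambda]$.
\end{proof}

\begin{lem}[Superposition of characteristics]\label{lem:super}
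Let $I=[v,v+\delta]$, and set $\widetilde\gamma(s):=M_I^{-1}\gamma(v+\delta s)$ for $s\in[0,1]$. There is $\theta\in C^1(\R;\R^{1+d})$, supported in $[0,1]$, with $\|\theta\|_{C^1}\le C$ and
\begin{equation}\label{eq:super}
y=\int_0^1(\theta(s)\cdot y)\,\widetilde\gamma(s)\,ds,\qquad\forall y\in\R^{1+d}.
\end{equation}
The constant does not depend on $v$ or $\delta$.
\end{lem}
\begin{proof}
Let $e$ be a unit vector. By \eqref{eq:john} and \eqref{eq:markov},
\[
1\le\max_{[0,1]}|e\cdot\widetilde\gamma|\le\sqrt{d+1},\qquad\max_{[0,1]}|e\cdot\widetilde\gamma'|\le2\kappa\sqrt{d+1}.
\]
So $|e\cdot\widetilde\gamma|\ge1/2$ on an interval of length $C^{-1}$. With $\chi(s):=s^2(1-s)^2$, the matrix $\Gamma:=\int_0^1\chi\,\widetilde\gamma\otimes\widetilde\gamma\,ds$ therefore satisfies $\Gamma\ge C^{-1}\mathrm{Id}$. Take $\theta:=\chi\,\Gamma^{-1}\widetilde\gamma$ on $[0,1]$ and $\theta:=0$ elsewhere.
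\end{proof}

\subsection{From characteristics to increments}\label{sub:incr}
Let $u$ be a solution with bounded datum. For a compact interval $J\subset(0,\infty)$ we write $\|X\|_J^2:=\E\int_{J\times\T}X^2\,dz$.

\begin{lem}\label{lem:one}
Let $\Psi\in C^1(\R^{1+d};\R^{1+d})$ be supported in $R\B$, with $\|\Psi\|_{C^1}\le H$. Let $I=[v,v+\delta]$, $T>0$, $L:=TM_I$, and
\[
X(z):=\int f(z+Ly,v)\dv\Psi(y)\,dy .
\]
If $r\ge RT$ and $J^r\subset(0,\infty)$, then
\[
\|X\|_J^2\le C\Big(\rho(J^r\times I)+\frac T{\delta^2}\,\sigma(J^r\times I)\Big),
\]
where $C$ also depends on $R$ and $H$.
\end{lem}
\begin{proof}
Fix $z\in J\times\T$ and consider the ellipsoid $\mathcal E:=z+L(R\B)$. The projection of $K_I$ on the time axis is $[-1,1]$. So, by \eqref{eq:john}, the projection of $\mathcal E$ has half-length between $RT/\sqrt{d+1}$ and $RT$. In particular, every time slice of $\mathcal E$ has $d$-dimensional measure at most $C|\det L|/T$. Set
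\[
P(z):=\frac{|\{z'\in\mathcal E:u(z')\in I\}|}{|\det L|},\qquad Q(z):=\frac{m(\mathcal E\times I)}{|\det L|}.
\]
With $\theta$ as in Lemma \ref{lem:super}, define $\varphi$ by
\[
\varphi(z+Ly,v+\delta s):=\frac T{\delta|\det L|}\,\Psi(y)\cdot\theta(s).
\]
We use its periodization in \eqref{eq:kin}; equivalently, we integrate in $x$ over $\R^d$. A change of variables gives
\[
\iint f\,\gamma\cdot\nabla\varphi=\int\!\!\int_0^1f(z+Ly,v+\delta s)\,\widetilde\gamma(s)\cdot\nabla_y\big(\Psi(y)\cdot\theta(s)\big)\,ds\,dy .
\]
If we replace $f(z+Ly,v+\delta s)$ by $f(z+Ly,v)$, the right-hand side becomes $X(z)$, because $\int_0^1\widetilde\gamma_i\theta_j\,ds=\delta_{ij}$ by \eqref{eq:super}. These two values of $f$ differ only if $u(z+Ly)\in I$. So the replacement costs at most $CP(z)$.

Since $|\partial_v\varphi|\le CT\delta^{-2}|\det L|^{-1}\one_{\mathcal E\times I}$, equation \eqref{eq:kin} now yields $X=Y-N$, where
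\[
|Y|\le CP+C\frac T{\delta^2}(P+Q),\qquad N:=\sum_k\iint g_k\,\varphi(t,x,u)\,dx\,d\beta_k .
\]
The bound on the slices of $\mathcal E$ gives $\int|\varphi(t,x,u)|\,dx\le C/\delta$ for every $t$. By It\^o's isometry,
\[
\E N^2\le\|G\|_\infty^2\,\E\int\Big(\int|\varphi(t,x,u)|\,dx\Big)^2dt\le\frac C\delta\,\E\iint|\varphi(t,x,u)|\,dx\,dt\le C\frac T{\delta^2}\,\E P .
\]
We have $|X|\le C$, and either $|X|\le2|Y|$ or $|X|\le2|N|$. Hence $X^2\le C|Y|+4N^2$. We take expectations and integrate in $z$. By Fubini's theorem,
\[
\E\int_{J\times\T}P\,dz\le C\rho(J^r\times I),\qquad\E\int_{J\times\T}Q\,dz\le C\bar m(J^r\times I),
\]
and the claim follows.
\end{proof}

\begin{prop}[Estimate on increments]\label{prop:incr}
There is $C_0$ with the following property. Let $\Lambda\ge1$, $0<\eps\le1/4$ and $h\in\R^d$. Let $V\subset[-\Lambda,\Lambda]$ be an interval, and set $V':=V+[0,\eps\Lambda]$. If $r\ge C_0|h|\Lambda^{-1}\eps^{-n}$ and $J^r\subset(0,\infty)$, then
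\begin{equation}\label{eq:incr}
\E\int_J\!\int_{\T}\!\int_V|f(t,x+h,v)-f(t,x,v)|\,dv\,dx\,dt
\le C\eps\Lambda\,\rho(J^r\times V')+\frac{C|h|}{\Lambda^2\eps^{n+1}}\,\sigma(J^r\times V').
\end{equation}
\end{prop}
\begin{proof}
Assume $h\ne0$. Set $\delta:=\eps\Lambda$, fix $v\in V$, and let $I_j:=[v,v+2^{-j}\delta]$ for $j\ge0$. Since $I_0\subset[-2\Lambda,2\Lambda]$, items (a) and (c) of Lemma \ref{lem:doubling} give $\|(\tau,\xi)\|_{I_0}\ge C_1^{-1}\eps^n\Lambda|\xi|$. By duality,
\[
\bar h:=(0,h)\in TK_{I_0},\qquad\text{where }T:=C_1|h|\Lambda^{-1}\eps^{-n}.
\]
Fix a smooth probability density $\phi$ supported in $\B$, and define
\[
L_j:=4^{-j}TM_{I_j},\qquad F_j(z):=\int f(z+L_jy,v)\phi(y)\,dy .
\]
By \eqref{eq:john} and Lemma \ref{lem:doubling}(a), the matrices $B_j:=L_j^{-1}L_{j+1}$ and their inverses are bounded by a constant. Also $|L_0^{-1}\bar h|\le\sqrt{d+1}$. Consider the kernels
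\[
\phi-|\det B_j|^{-1}\phi(B_j^{-1}\,\cdot\,)\qquad\text{and}\qquad\phi(\,\cdot-L_0^{-1}\bar h)-\phi .
\]
They have zero integral, and their supports and $C^1$ norms are uniformly bounded. Integrating in one variable at a time, we write each of them as $\dv\Psi$, with $\Psi$ as in Lemma \ref{lem:one} and with $R,H$ depending only on $d$ and $A$. Put $C_0:=RC_1$.

The first kernel produces $F_j-F_{j+1}$, and the second produces $F_0(\cdot+\bar h)-F_0$. Since $4^{-j}T/(2^{-j}\delta)^2=T/\delta^2$, Lemma \ref{lem:one} gives
\[
\|F_j-F_{j+1}\|_J^2\le Ce_j(v),\qquad\|F_0(\cdot+\bar h)-F_0\|_J^2\le Ce_0(v),
\]
where $e_j(v):=\rho(J^r\times I_j)+T\delta^{-2}\sigma(J^r\times I_j)$.

As $L_j\to0$, we have $\|F_j-f(\cdot,v)\|_J\to0$. The norm $\|\cdot\|_J$ is invariant under spatial translations, and $f$ takes only the values $0$ and $1$. Therefore
\[
\begin{split}
\E\int_{J\times\T}|f(z+\bar h,v)-f(z,v)|\,dz&=\|f(\cdot+\bar h,v)-f(\cdot,v)\|_J^2\\
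&\le C\Big(\sum_{j\ge0}e_j(v)^{1/2}\Big)^2\le C\sum_{j\ge0}2^{j/2}e_j(v).
\end{split}
\]
Finally, by Fubini's theorem,
\[
\int_Ve_j(v)\,dv\le2^{-j}\Big(\delta\,\rho(J^r\times V')+\frac T\delta\,\sigma(J^r\times V')\Big).
\]
Summing over $j$ and inserting the values of $\delta$ and $T$, we obtain \eqref{eq:incr}.
\end{proof}

\section{Main theorems}\label{sec:main}

In Section \ref{sub:bounds} we combine Proposition \ref{prop:incr} with the energy inequality to prove the uniform bounds. In Section \ref{sub:sync} we show that two solutions that return to a compact set must merge. Section \ref{sub:proofs} concludes.

Replacing $u$ by $u-c$ and $A$ by $A(\cdot+c)$ preserves all the hypotheses. So \textbf{from now on $c=0$}.

\subsection{Bounds independent of the datum}\label{sub:bounds}

\begin{proof}[Proof of \eqref{eq:mom} and \eqref{eq:reg}]
By (S2) and Fatou's lemma we may assume that $b$ is bounded. By H\"older's inequality we may assume $q\ge3$. Constants may now depend on $q$.

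\smallskip
\noindent\textbf{First step.} We claim that, if $0<r\le1$ and $J^r\subset(0,\infty)$, then
\begin{equation}\label{eq:hole}
\int_Jy_q\le\frac12\int_{J^r}y_q+Cr^{-q}|J^r| .
\end{equation}
For real numbers $\alpha<\beta$ one has $(\beta-\alpha)^q\le C\int_\alpha^\beta|v|^{q-1}dv$. Since $u(t)$ has zero mean, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\int_{\T}|u(t)|^q\,dx\le C\int_{[0,1]^d}\int_{\T}\int_\R|v|^{q-1}|f(t,x+h,v)-f(t,x,v)|\,dv\,dx\,dh .
\end{equation}
Let $\eps\in(0,1/4]$, to be chosen below, and set $\Lambda_0:=2\max\{1,C_0\sqrt d\,\eps^{-n}\}/r$. The levels $|v|\le\Lambda_0$ contribute at most $C\Lambda_0^q$ to \eqref{eq:jensen}.

The other levels are covered by the intervals $V=\pm[\Lambda/2,\Lambda]$, with $\Lambda=2^i\Lambda_0$ and $i\ge1$. To each of them we apply Proposition \ref{prop:incr}, with $r/2$ in place of $r$. The intervals $V'$ have bounded overlap, and $\Lambda/4\le|v|\le2\Lambda$ on $V'$. Multiplying \eqref{eq:incr} by $\Lambda^{q-1}$ and summing, we get
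\[
\int_Jy_q\le C_\eps r^{-q}|J|+C\eps\int_{J^r}y_q+C_\eps\int_{J^{r/2}\times\R}|v|^{q-3}\,d\sigma .
\]
Here $C$ does not depend on $\eps$, so we can fix $\eps$ with $C\eps\le1/4$.

We now use \eqref{eq:energy} with $p=q-1$ and $t=\max J^r$, and we average over $s\in(\min J^r,\min J^{r/2})$. Together with the definition of $\rho$, this gives
\[
\int_{J^{r/2}\times\R}|v|^{q-3}\,d\sigma\le C\int_{J^r}\big(r^{-1}y_{q-1}+y_{q-3}\big).
\]
By Young's inequality, $C_\eps C(r^{-1}y_{q-1}+y_{q-3})\le\frac14y_q+C'r^{-q}$. This proves \eqref{eq:hole}.

\smallskip
\noindent\textbf{Second step.} Fix $t>0$ and set $\ell:=\min\{t,1\}/4$. Let $\vartheta:=(3/4)^{1/q}$, and define
\[
r_i:=\ell(1-\vartheta)\vartheta^i,\qquad J_0:=[t-\ell,t+\ell],\qquad J_{i+1}:=J_i^{\,r_i}.
\]
All the $J_i$ lie in $[t-2\ell,t+2\ell]$, where $y_q$ is bounded by (S1). Iterating \eqref{eq:hole}, we find
\[
\int_{J_0}y_q\le C\ell\sum_{i\ge0}2^{-i}r_i^{-q}\le C\ell^{1-q}.
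\]
By \eqref{eq:energy}, $y_q(t)\le y_q(s)+C\int_{J_0}(1+y_q)$ for $s\in(t-\ell,t)$. Averaging over $s$ gives $y_q(t)\le C\ell^{-q}$, which is \eqref{eq:mom}.

\smallskip
\noindent\textbf{Third step.} Let $t\ge1$, $J:=[t,t+1]$ and $r:=1/4$. By \eqref{eq:mom}, and by \eqref{eq:energy} with $p=2$, we have $\sigma(J^r\times\R)+\int_{J^r}y_1\le C$. For $|h|$ bounded below, \eqref{eq:reg} follows from \eqref{eq:mom}.

For $|h|$ small, set $\eps:=|h|^{1/(n+2)}$. Then $\eps\le1/4$ and $C_0|h|\eps^{-n}\le r$. Apply Proposition \ref{prop:incr} with $V=[-1,1]$ and $\Lambda=1$, and with $V=\pm[\Lambda/2,\Lambda]$ and $\Lambda=2,4,8,\dots$. Summing, we obtain
\[
\int_J\E\|u(s,\cdot+h)-u(s)\|_{L^1}\,ds\le C\eps\int_{J^r}(1+y_1)+C\eps\,\sigma(J^r\times\R)\le C\eps .\qedhere
\]
\end{proof}

By \eqref{eq:mom} and \eqref{eq:reg}, for $0<s<1/(n+2)$ the integral $\int_t^{t+1}\E\|u\|_{W^{s,1}}$ is bounded, uniformly in $t\ge1$ and $b\in L^1_0$. Balls of $W^{s,1}(\T)$ are relatively compact in $L^1$. Hence, for every $\alpha>0$, there is a compact set $\mathcal K\subset L^1_0$ such that
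\begin{equation}\label{eq:tight}
\int_t^{t+1}\PP\big(u(t';b)\notin\mathcal K\big)\,dt'\le\alpha,\qquad\forall t\ge1,\quad\forall b\in L^1_0 .
\end{equation}

\subsection{Small noise and synchronization}\label{sub:sync}
In this subsection we only assume the hypotheses of Theorem \ref{thm:uniq}. We normalize $W(0)=0$ and set
\[
\Omega_{T,\eta}:=\Big\{\sup_{0\le t\le T}\|W(t)\|_{C^1}\le\eta\Big\}.
\]
By \eqref{eq:noise}, $W$ is a centered Gaussian element of the separable Banach space $C([0,T];C^1(\T))$. So $\PP(\Omega_{T,\eta})>0$ for all $T,\eta>0$.

\begin{lem}\label{lem:small}
Let $b\in C^1(\T)$ and $T,\eps>0$. There is $\eta>0$ such that $\|u(T;b)-S_Tb\|_{L^1}\le\eps$ almost surely on $\Omega_{T,\eta}$.
\end{lem}
\begin{proof}
Let $k$ be an affine function of $t$. Let $\psi\in C^\infty_c([0,T)\times\T)$ and $\Theta\in C_c^\infty(\R)$, and consider the random test function
\[
\varphi:=\psi(t,x)\,\Theta\big(v-W(t,x)-k(t)\big).
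\]
We mollify \eqref{eq:kin} in $(x,v)$, multiply by $\varphi$ using It\^o's product rule, integrate in $(x,v)$, and remove the mollification. Since $\int f\,\partial_v\varphi\,dv=\varphi(z,u)$, the two stochastic integrals cancel. The terms containing $G^2\partial_v\varphi(z,u)$ also cancel. Their coefficients are $\frac12$ from \eqref{eq:kin}, $\frac12$ from It\^o's formula for $\varphi$, and $-1$ from the covariation. Hence, almost surely,
\[
\iint f\Big(\Theta\,\gamma\cdot\nabla_z\psi-\psi\,\Theta'\,(\dot k+a(v)\cdot\nabla W)\Big)dz\,dv+\iint(f\varphi)|_{t=0}\,dx\,dv=\int\psi\,\Theta'\,dm,
\]
where $\Theta$ and $\Theta'$ are evaluated at $v-W-k$.

The measure $m$ is finite on $[0,T]\times\T\times\R$, and $u$ has finite moments of every order. So this pathwise identity extends to smooth nondecreasing $\Theta$ that equal $0$ on $(-\infty,0]$ and $1$ near $+\infty$. Let such $\Theta$ increase to $\one_{(0,\infty)}$, and set $w:=u-W$. Almost surely, for all $k$,
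\begin{equation}\label{eq:path}
\partial_t(w-k)^++\dv\Big(\one_{\{w>k\}}\big(A(w+W)-A(k+W)\big)\Big)\le-\one_{\{w>k\}}\big(\dot k+a(k+W)\cdot\nabla W\big)
\end{equation}
in distributions, and $w(0)=b$. The same argument applies to $-u$, and gives the analogous inequality for $(k-w)^+$.

Set $R:=\|b\|_\infty+1$, and take $\eta\le1$ with $\eta\max_{|v|\le R+1}|a(v)|\le1/T$. We work on $\Omega_{T,\eta}$. For $k(t):=\|b\|_\infty+t/T$, the right-hand side of \eqref{eq:path} is nonpositive. Integrating in $x$ gives $w\le R$, and in the same way $w\ge-R$.

For constant $k\in[-R,R]$, the flux in \eqref{eq:path} now differs from $\one_{\{w>k\}}(A(w)-A(k))$ by at most $C\eta$, and the right-hand side is bounded by $C\eta$. The same holds for $(k-w)^+$. Adding the two inequalities, we can apply Proposition \ref{prop:kuz} once $\eta$ is small. We get $\|u(T)-S_Tb\|_{L^1}\le\eta+C\sqrt\eta$.
\end{proof}

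\begin{prop}\label{prop:sync}
Let $u_1,u_2$ be $L^1_0$-valued solutions driven by the same noise, whose initial data are independent of $(W(t))_{t\ge0}$. Assume that for every $\alpha>0$ there are a compact set $\mathcal K\subset L^1_0$ and times $t_j\to\infty$ with
\[
\PP\big(u_1(t_j)\in\mathcal K,\ u_2(t_j)\in\mathcal K\big)\ge1-\alpha,\qquad\forall j .
\]
Then $\|u_1(t)-u_2(t)\|_{L^1}\to0$ almost surely.
\end{prop}
\begin{proof}
By (S2), the distance $\|u_1(t)-u_2(t)\|_{L^1}$ decreases to a limit $D$. Fix $\eps,\alpha>0$, and let $\mathcal K$ and $t_j$ be as in the statement. Cover $\mathcal K$ with finitely many balls of radius $\eps$ centered at functions $b_i\in C^1\cap L^1_0$.

By Proposition \ref{prop:decay}, there is $T$ with $\|S_Tb_i\|_{L^1}\le\eps$ for all $i$. Choose $\eta$ as in Lemma \ref{lem:small}, valid for all the $b_i$. By (S2), almost surely on $\Omega_{T,\eta}$ we have $\|u(T;b)\|_{L^1}\le3\eps$ for every $b\in\mathcal K$.

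Let $\mathcal F_t$ be generated by the data and by the noise up to time $t$. Set $E:=\{D\le6\eps\}$ and $E_j:=\{u_1(t_j),u_2(t_j)\in\mathcal K\}$. The increments of the noise after $t_j$ are independent of $\mathcal F_{t_j}$. Therefore
\[
\PP(E\,|\,\mathcal F_{t_j})\ge\PP(\Omega_{T,\eta})>0\qquad\text{on }E_j .
\]
By L\'evy's zero-one law, the left-hand side tends to $0$ almost surely outside $E$. So $\PP(E_j\setminus E)\to0$, and $\PP(E)\ge1-\alpha$. Since $\alpha$ and $\eps$ are arbitrary, $D=0$ almost surely.
\end{proof}

\subsection{Conclusion of the proofs}\label{sub:proofs}

\begin{proof}[Proof of Theorem \ref{thm:uniq}]
Let $\mu_1,\mu_2$ be invariant, and let $u_i$ be a solution with initial law $\mu_i$. Probability measures on $L^1_0$ are tight, so Proposition \ref{prop:sync} applies. Since $u_i(t)$ has law $\mu_i$ for every $t$, we conclude that $\mu_1=\mu_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:erg}]
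By Lemma \ref{lem:doubling}(b), the results of Section \ref{sub:sync} are available.

(a) By \eqref{eq:tight}, Proposition \ref{prop:sync} applies to any two deterministic data. This proves the almost sure convergence. Set
\[
\Delta_t(b,b'):=\E\|u(t;b)-u(t;b')\|_{L^1}.
\]
These functions decrease to $0$ pointwise and are $1$-Lipschitz in each variable. So they tend to $0$ uniformly on compact sets.

Fix $\alpha>0$, and let $\mathcal K$ be as in \eqref{eq:tight}. Given $b$ and $b'$, there is $s\in[1,2]$ such that $u(s;b)$ and $u(s;b')$ both lie in $\mathcal K$ with probability at least $1-2\alpha$. On the complementary event we use (S2), the Cauchy--Schwarz inequality and \eqref{eq:mom}. For $t\ge2$ we obtain
\[
\Delta_t(b,b')=\E\,\Delta_{t-s}\big(u(s;b),u(s;b')\big)\le\sup_{\mathcal K\times\mathcal K}\Delta_{t-2}+C\sqrt\alpha .
\]
The right-hand side does not depend on $b,b'$. Hence $\omega(t)\to0$.

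(c) If $s<t$, and if $b,b'$ are random elements of $L^1_0$ independent of the increments of the noise after time $s$, then
\begin{equation}\label{eq:omega}
\E\|u(t;s,b)-u(t;s,b')\|_{L^1}\le\omega(t-s).
\end{equation}
Take $b=0$ and $b'=u(s;s',0)$, with $s'<s$. We see that $u(t;s,0)$ is Cauchy in $L^1(\Omega;L^1_0)$ as $s\to-\infty$. Its limit $u^*(t)$ is adapted, and its law $\mu_0$ does not depend on $t$. By (S2), $u^*(t)=u(t;s,u^*(s))$ almost surely for all $s<t$. Any two adapted solutions defined for all times coincide, as we see by letting $s\to-\infty$ in \eqref{eq:omega}.

(b) The measure $\mu_0$ is invariant by the previous step, and it is unique by Theorem \ref{thm:uniq}. The bound on the Wasserstein distance is \eqref{eq:omega} with $s=0$ and $b'=u^*(0)$.
\end{proof}

The last assertion of Theorem \ref{thm:bounds} follows by integrating \eqref{eq:mom} and \eqref{eq:reg} with respect to $d\mu_0(b)$.

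\section{Some applications}\label{sec:ex}

\begin{exa}[The multidimensional Burgers equation]
For \eqref{eq:burgers} we have $\gamma(v)=(1,v,\dots,v^d/d!)$. So Theorems \ref{thm:erg} and \ref{thm:bounds} apply in every dimension, with $n=d$.

Let $e_0,\dots,e_d$ be the standard basis of $\R^{1+d}$. Define $Ne_j:=e_{j+1}$ for $j<d$, $Ne_d:=0$, and $D_\delta e_j:=\delta^je_j$. Then $\gamma(v+\delta s)=e^{vN}D_\delta\gamma(s)$, and hence
\[
TK_{[v,v+\delta]}=e^{vN}\,TD_\delta\,K_{[0,1]}.
\]
The map $e^{vN}$ is the change of variables induced by an intrinsic translation in the filiform group of step $d+1$. The map $TD_\delta$ is induced by a diagonal automorphism of that group, which is the Carnot dilation when $T=\delta$. Thus all the boxes of Section \ref{sec:box} are images of a single one.
\end{exa}

\begin{exa}[Other fluxes]
If $d=1$, Theorem \ref{thm:erg} applies to every polynomial flux of degree at least $2$, convex or not. It also applies whenever $A''(v)$ is comparable to $(1+|v|)^\beta$ for some $\beta\ge0$. For $d\ge2$, Theorem \ref{thm:uniq} covers some degenerate fluxes too, such as $A(v)=\lambda v^2$ where $\lambda\in\R^d$ has rationally independent components.
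\end{exa}

\begin{rem}\label{rem:sharp}
Some nondegeneracy of the flux is necessary. Suppose that $\xi\cdot a\equiv\lambda$ for some $\xi\in\Z^d\setminus\{0\}$, and that $\widehat g_k(\xi)\neq0$ for some $k$. Then $e^{2\pi i\lambda t}\widehat u(t,\xi)-\widehat u(0,\xi)$ is a Gaussian martingale whose variance tends to infinity. So there is no invariant measure.

The power $t^{-q}$ in \eqref{eq:mom} cannot be improved. Indeed, for $d=1$, $A(v)=v^2/2$ and $W=0$, the periodic extension of $x/(t+s)$ from $|x|<1/2$ is an entropy solution for every $s>0$.
\end{rem}

\begin{thebibliography}{99}
\bibitem{ACCM} F. Ancona, L. Caravenna, A. J. Cliffe, E. Marconi, \emph{On the regularity of continuous solutions to multidimensional scalar conservation laws with bounded source}, arXiv:2509.00977.
\bibitem{ADDL} G. Antonelli, D. Di Donato, S. Don, E. Le Donne, \emph{Characterizations of uniformly differentiable co-horizontal intrinsic graphs in Carnot groups}, arXiv:2005.11390.
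\bibitem{Bor} A. Boritchev, \emph{Sharp estimates for turbulence in white-forced generalised Burgers equation}, Geom. Funct. Anal. 23 (2013).
\bibitem{BP} F. Bouchut, B. Perthame, \emph{Kru\v zkov's estimates for scalar conservation laws revisited}, Trans. Amer. Math. Soc. 350 (1998).
\bibitem{CP} G.-Q. Chen, P. H. C. Pang, \emph{Nonlinear anisotropic degenerate parabolic-hyperbolic equations with stochastic forcing}, J. Funct. Anal. 281 (2021).
\bibitem{COW} G. Crippa, F. Otto, M. Westdickenberg, \emph{Regularizing effect of nonlinearity in multidimensional scalar conservation laws}, Lect. Notes Unione Mat. Ital. 5, Springer, 2008.
\bibitem{Daf} C. M. Dafermos, \emph{Long time behavior of periodic solutions to scalar conservation laws in several space dimensions}, SIAM J. Math. Anal. 45 (2013).
\bibitem{DV10} A. Debussche, J. Vovelle, \emph{Scalar conservation laws with stochastic forcing}, J. Funct. Anal. 259 (2010).
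\bibitem{DV15} A. Debussche, J. Vovelle, \emph{Invariant measure of scalar first-order conservation laws with stochastic forcing}, Probab. Theory Related Fields 163 (2015).
\bibitem{DS} N. Dirr, P. E. Souganidis, \emph{Large-time behavior for viscous and nonviscous Hamilton--Jacobi equations forced by additive noise}, SIAM J. Math. Anal. 37 (2005).
\bibitem{EKMS} W. E, K. Khanin, A. Mazel, Ya. Sinai, \emph{Invariant measures for Burgers equation with stochastic forcing}, Ann. of Math. 151 (2000).
\bibitem{GL} B. Gess, X. Lamy, \emph{Regularity of solutions to scalar conservation laws with a force}, arXiv:1707.06866.
\bibitem{IK} R. Iturriaga, K. Khanin, \emph{Burgers turbulence and random Lagrangian systems}, Comm. Math. Phys. 232 (2003).
\bibitem{LPT} P.-L. Lions, B. Perthame, E. Tadmor, \emph{A kinetic formulation of multidimensional scalar conservation laws and related equations}, J. Amer. Math. Soc. 7 (1994).
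\bibitem{Mar} E. Marconi, \emph{On the structure of weak solutions to scalar conservation laws with finite entropy production}, Calc. Var. Partial Differential Equations 61 (2022).
\bibitem{MR} S. Martel, J. Reygner, \emph{Viscous scalar conservation law with stochastic forcing: strong solution and invariant measure}, NoDEA 27 (2020).
\bibitem{Pan} E. Yu. Panov, \emph{On a condition of strong precompactness and the decay of periodic entropy solutions to scalar conservation laws}, Netw. Heterog. Media 11 (2016).
\bibitem{SS} D. Serre, L. Silvestre, \emph{Multi-dimensional Burgers equation with unbounded initial data: well-posedness and dispersive estimates}, arXiv:1808.07467.
\bibitem{Sil} L. Silvestre, \emph{Oscillation properties of scalar conservation laws}, arXiv:1708.03401.
\end{thebibliography}

\end{document}
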